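\documentclass[10pt,fleqn,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\labelenumi}{\alph{enumi}.}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\leLR}{\leq_{\mathcal{LR}}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\pr}{pr}
\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{lemmadef}[theorem]{Lemma and definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
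\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{convention}{Convention}

\title{On canonical ideals and the Kazhdan-Lusztig order in type $B$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Kazhdan-Lusztig basis of a Hecke algebra with unequal parameters defines a preorder on the irreducible characters of a finite Coxeter group. Geck conjectured that this preorder can be recovered from parabolic induction, $\ba$-invariants and the sign character. The open case is type $B_n$, where not even a conjectural formula valid for all parameters was available.

We determine the preorder in type $B_n$ for all positive weight functions: it is the termwise comparison of the shifted contents of two bipartitions. This completes the proof of Geck's conjecture. It also shows that the description by the dominance order, proposed by Bonnaf\'e, Geck, Iancu and Lam for $ra<b<(r+1)a$, is correct exactly when $n\leq 2r+4$. The main tool is a variant of Hahn's basis-free canonicalisation, applied to ideals which have no standard basis.
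\end{abstract}

\section{Introduction}

Let $W$ be a finite Coxeter group with a positive weight function $L$. Its Iwahori-Hecke algebra is split semisimple over a field of rational functions, so that two-sided ideals correspond to subsets of $\Irr(W)$. The ideals spanned by Kazhdan-Lusztig basis elements (see \cite{KL} and \cite{Lu03}) correspond to the order ideals of a preorder $\leLR$ on $\Irr(W)$. The associated poset is the poset of two-sided cells.

In \cite{Ge12} Geck defined an elementary preorder $\preceq_L$ on $\Irr(W)$ and conjectured that it equals $\leLR$. He proved this for equal parameters, using deep results on unipotent classes, and verified it in types $I_2(m)$ and $F_4$. This leaves type $B_n$, with weight $b$ on the special generator and weight $a$ on the others.

For $b>(n-1)a$ both preorders are the dominance order on bipartitions (see \cite{GI06} and \cite{GI13}). For $ra<b<(r+1)a$ Bonnaf\'e, Geck, Iancu and Lam proposed in \cite[Remark 1.2]{BGIL} that $\leLR$ is the dominance order on partitions with $2$-core $(r,r-1,\ldots,1)$. Geck and Iancu showed in \cite{GI13} that $\preceq_L$ implies dominance of symbols and that the converse can fail. Guilhot and Jacon proved the converse for $b\in a\IZ$ in \cite{GJ}. These two papers study $\preceq_L$ and do not bound $\leLR$ from above for general parameters.

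The answer turns out to be as follows. Give a box of content $c$ in a bipartition the \emph{position} $b+2ac$ if it lies in the first component and $-b+2ac$ if it lies in the second. Let $\theta_1(\lambda)\geq\ldots\geq\theta_n(\lambda)$ be the positions of the boxes of $\lambda$. Theorem \ref{main} states that for all $a,b>0$
\[\lambda\leLR\mu \iff \lambda\preceq_L\mu \iff \theta_i(\lambda)\leq\theta_i(\mu)\text{ for all }i.\]
The proof uses neither positivity nor Lusztig's conjectures \textbf{P1}--\textbf{P15}.

The difficulty is to show that a given ideal is spanned by Kazhdan-Lusztig basis elements without knowing these elements. Hahn observed in \cite{Hahn} that canonicalisation does not need a standard basis. It only needs a \emph{shadow}, that is, a family of subspaces indexed by a poset which is canonical up to lower terms. We use this idea with pairs of tableaux in place of the Bruhat order. Our shadow is built from the operators in Webster's diagrammatic algebras \cite{We}, which also underlie the cellular bases in \cite{Bo}. The decisive point is that its leading terms have exactly the right size both at $v=0$ and at $v=\infty$.

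\medbreak
Section \ref{sec:can} proves the version of canonicalisation that we need. Section \ref{sec:orders} defines the three preorders and states the main theorem.

Section \ref{sec:ideals} constructs the shadow and deduces the upper bound for $\leLR$.

Section \ref{sec:ind} obtains the lower bound from parabolic induction. It relies on a combinatorial lemma which is proved in the appendix.

Section \ref{sec:app} contains the applications to Geck's conjecture, to the dominance order and to the dependence on the parameters.

\section{Canonicalisation of subspaces}\label{sec:can}

Put $\cA:=\IR[v^{\pm1}]$ and $K:=\IR(v)$, with the involution $\overline v=v^{-1}$. Let $\val$ be the order of vanishing at $v=0$ and $\cO\subseteq K$ its valuation ring. Then $\overline\cO$ is the local ring at $v=\infty$.

Fix a finite-dimensional real vector space $M$. The module $\widehat M:=\cA\otimes M$ with the involution $\iota(f\otimes m):=\overline f\otimes m$ is a canonical module in the sense of \cite{Hahn}. Extend $\iota$ to $V:=K\otimes M$ and put $\cL:=\cO\otimes M$. Note that
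\begin{equation}\label{eq:triple}
\widehat M\cap\cL\cap\iota\cL=M.
\end{equation}

\begin{definition}
A $K$-subspace $U\subseteq V$ is \emph{canonical} if it is spanned by $U\cap M$.
\end{definition}

\begin{definition}
Let $\Pi$ be a finite poset. A \emph{$\Pi$-grading} of $V$ is a decomposition $V=\bigoplus_{\pi\in\Pi}V_\pi$ into $\iota$-stable $K$-subspaces such that the projections $\pr_\pi$ preserve $\cL$.

A \emph{rational shadow} for this grading is a family of real subspaces $N_\pi\subseteq\widehat M$ such that
\begin{enumerate}
\item $N_\pi\subseteq\bigoplus_{\pi'\leq\pi}V_{\pi'}$ and
\item $\pr_\pi$ maps an $\IR$-basis of $N_\pi$ to a family which is both an $\cO$-basis of $\cL\cap V_\pi$ and an $\overline\cO$-basis of $\iota\cL\cap V_\pi$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{can}
Let $(N_\pi)$ be a rational shadow.
\begin{enumerate}
\item For each $m\in N_\pi$ there is a unique $c(m)\in M$ with $c(m)\equiv\pr_\pi(m)\bmod v\cL$. It satisfies $c(m)\in m+\sum_{\pi'<\pi}\cA N_{\pi'}$.
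\item For every order ideal $\Pi'\subseteq\Pi$ the subspace $\bigoplus_{\pi\in\Pi'}V_\pi$ is canonical.
\end{enumerate}
\end{theorem}
\begin{proof}
We have $K=\cA+(v\cO\cap\overline\cO)$. To see this, subtract from a rational function the terms of degree $\leq0$ of its expansion at $0$ and the terms of degree $>0$ of its expansion at $\infty$. Condition b.\ therefore gives
\[V_{\pi'}=\cA\pr_{\pi'}(N_{\pi'})+(V_{\pi'}\cap v\cL\cap\iota\cL).\]
Start with $m$ and run downwards through the $\pi'<\pi$ along a linear extension of $\Pi$. At each step subtract an element of $\cA N_{\pi'}$ so that the $\pi'$-component lies in $v\cL\cap\iota\cL$. This changes neither the $\pi$-component nor the components already treated. The result $c(m)$ lies in $M$ by \eqref{eq:triple}. It is unique because $M\cap v\cL=0$.

The spaces $c(N_\pi)$ with $\pi\in\Pi'$ lie in $\bigoplus_{\pi\in\Pi'}V_\pi$ and span it by triangularity.
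\end{proof}

\begin{remark}
This is modelled on \cite[Theorem 2.11 and Corollary 2.12]{Hahn}. There the shadow itself determines which elements count as positive. Here the lattice $\cL$ is prescribed and the grading exists only over $K$. The use of two lattices goes back to Kashiwara \cite{Ka}, and the correction procedure is that of Lascoux, Leclerc and Thibon \cite{LLT}.
\end{remark}

\section{Hecke algebras, cells and preorders}\label{sec:orders}

Let $(W,S)$ be a finite Coxeter group and $L$ a weight function with values in a totally ordered abelian group $\Gamma$. We always assume $L(s)>0$ for all $s\in S$.

\begin{definition}[cf.\ \cite{Lu03} and \cite{GP}]
The Hecke algebra $H$ over $\IR[\Gamma]$ has the standard basis $(T_w)$, with $(T_s-v^{L(s)})(T_s+v^{-L(s)})=0$. It has a semilinear ring involution $\iota$ with $\iota(T_s)=T_s^{-1}$. The \emph{Kazhdan-Lusztig basis} consists of the $\iota$-invariant elements $C_w\in T_w+\sum_y\IZ[\Gamma_{>0}]T_y$.

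We write $y\leLR w$ if $C_y$ lies in every two-sided ideal which contains $C_w$ and is spanned by Kazhdan-Lusztig basis elements. The equivalence classes are the \emph{two-sided cells}. Over the field of fractions the simple $H$-modules are indexed by $\Irr(W)$, and each occurs in the subquotient of $H$ attached to exactly one two-sided cell. This transfers $\leLR$ to $\Irr(W)$.

The trace $\tau(T_w):=\delta_{w,1}$ decomposes as $\tau=\sum_E s_E^{-1}\chi_E$. The lowest exponent of the Schur element $s_E$ is denoted by $-2\ba_E$.
\end{definition}

\begin{definition}[cf.\ {\cite[Section 2]{Ge12}}]
For $J\subseteq S$, $F\in\Irr(W_J)$ and $E\in\Irr(W)$ write $F\uparrow E$ if $E$ occurs in $\Ind_{W_J}^W F$. Write $F\rightsquigarrow E$ if in addition $\ba_F=\ba_E$.

By induction on $|S|$ define $\preceq_L$ as the smallest preorder on $\Irr(W)$ with the following property: If $J\subsetneq S$, $F\preceq_L F'$ in $\Irr(W_J)$, $F\uparrow E$ and $F'\rightsquigarrow E'$, then
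\[E\preceq_L E'\quad\text{and}\quad E'\otimes\sgn\preceq_L E\otimes\sgn.\]
\end{definition}

\begin{remark}\label{product}
Tensoring with $\sgn$ reverses $\preceq_L$. For a direct product of Coxeter groups, $E_1\preceq_L E_1'$ implies $E_1\boxtimes E_2\preceq_L E_1'\boxtimes E_2$ for all $E_2$. This follows by induction on the rank of the first factor because $\ba$-invariants are additive.
\end{remark}

Geck's conjecture \cite[Conjecture 2.12]{Ge12} says that $\preceq_L$ and $\leLR$ coincide. We will use the following known part of it.

\begin{theorem}[Geck, {\cite[Sections 3 and 4]{Ge12}}]\label{geck}
\leavevmode
\begin{enumerate}
\item $E\preceq_L E'$ implies $E\leLR E'$ for every $(W,S,L)$.
\item The converse holds if $L$ is constant on $S$, and for all $L$ in types $I_2(m)$ and $F_4$.
\end{enumerate}
\end{theorem}

From now on $W=W_n$ has type $B_n$, with generators $s_0,\ldots,s_{n-1}$ and weights $L(s_0)=b$ and $L(s_i)=a$ for $i\geq1$. Its irreducible characters are indexed by the bipartitions $\lambda=(\lambda^1,\lambda^2)$ of $n$, the trivial character being $((n),\emptyset)$. Tensoring with $\sgn$ swaps and transposes the two components. We denote this operation by $\lambda\mapsto\lambda^\dagger$.

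\begin{definition}
Put $b_1:=b$ and $b_2:=-b$. The box $\gamma$ in row $i$ and column $j$ of component $c$ has the \emph{position} $\theta(\gamma):=b_c+2a(j-i)$. Let $D_\lambda(t)$ be the number of boxes of $\lambda$ with position $>t$.

For bipartitions of $n$ write $\lambda\sqsubseteq\mu$ if $D_\lambda(t)\leq D_\mu(t)$ for all $t$. Equivalently, some bijection from the boxes of $\lambda$ to those of $\mu$ weakly increases all positions.
\end{definition}

\begin{remark}
Orders of this kind are familiar from category $\cO$ of cyclotomic Cherednik algebras, usually with an additional condition on residues. See \cite{DG}, \cite{CGG} and \cite{We}.
\end{remark}

\begin{theorem}\label{main}
In type $B_n$ the preorders $\leLR$, $\preceq_L$ and $\sqsubseteq$ coincide for all $a,b>0$.
\end{theorem}

\begin{convention}
In the proof we assume $\Gamma=\IZ$. This is no loss of generality. The rational convex hull of finitely many positive elements of $\IZ a+\IZ b$ does not contain $0$. Hence some homomorphism $\IZ a+\IZ b\to\IZ$ preserves the signs of any given finite set of elements. Let this set contain $a$, $b$, the differences of positions, and the differences between any two exponents which occur in the $C_w$, in their structure constants, or in the Schur elements of parabolic subgroups. The resulting specialisation changes none of the three preorders.
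\end{convention}

\section{Canonical ideals}\label{sec:ideals}

We will apply Section \ref{sec:can} to $M:=\bigoplus_w\IR C_w$. Thus $\widehat M=H$, $V=KH$ and $\cL=\bigoplus_w\cO T_w$. Write $T_i:=T_{s_i}$, $q:=v^{2a}$ and $t_+:=\max(t,0)$.

\subsection{Preparations}

We recall the seminormal representations from \cite{AK}. The Jucys-Murphy elements $X_1:=T_0$ and $X_{i+1}:=T_iX_iT_i$ commute. Give a box $\gamma$ the \emph{label} $\xi(\gamma):=v^{\theta(\gamma)}$ in the first component and $\xi(\gamma):=-v^{\theta(\gamma)}$ in the second. A bipartition is determined by its multiset of labels.

The simple $KH$-module $V_\lambda$ has a basis $(f_P)$ indexed by the standard tableaux of shape $\lambda$, and $X_i$ acts on $f_P$ by the label of the box containing $i$. The sequence $\xi_P$ of these eigenvalues determines $P$. Therefore the projection onto $Kf_P$ is given by a primitive idempotent $e_P$ which is a polynomial in the $X_i$. We have
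\begin{equation}\label{eq:lines}
KH=\bigoplus_{(P,Q)}e_P\,KH\,e_Q,
\end{equation}
where $(P,Q)$ runs over the pairs of equal shape and all summands are lines.

\begin{lemmadef}\label{form}
Let $\flat$ be the linear anti-involution $T_w\mapsto T_{w^{-1}}$. Put $\langle h,h'\rangle:=\tau(hh'^\flat)$ and $\nu(h):=\frac12\val\langle h,h\rangle$.
\begin{enumerate}
\item $\cL=\{h\mid\nu(h)\geq0\}$, and every orthogonal projection preserves $\cL$.
\item The lines in \eqref{eq:lines} are pairwise orthogonal and $\iota$-stable.
\end{enumerate}
\end{lemmadef}
\begin{proof}
a. The $T_w$ are orthonormal, and the lowest terms in a sum of squares cannot cancel. Hence $\nu(h)$ is the least valuation of a coefficient of $h$, and $\nu(h+h')=\min(\nu(h),\nu(h'))$ if $h$ and $h'$ are orthogonal.

b. We have $X_i^\flat=X_i$, $\iota(X_i)=X_i^{-1}$ and $\overline{\xi(\gamma)}=\xi(\gamma)^{-1}$. So both $\flat$ and $\iota$ fix every $e_P$.
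\end{proof}

\begin{definition}\label{abacus}
The \emph{abacus} has two runners. Runner $c$ has the \emph{sites} $b_c+a+2a\IZ$. A bipartition $\lambda$ has \emph{beads} on the sites $b_c+a+2a(\lambda^c_i-i)$ with $i\geq1$, and \emph{gaps} on the others. Adding a box of position $\theta$ raises a bead by one step, from $\theta-a$ to $\theta+a$.

Let $\Theta:=(b+2a\IZ)\cup(-b+2a\IZ)$. For $t\in\IR\setminus\Theta$ each runner has exactly one site in $(t-a,t+a)$. We call these the \emph{sites at $t$}. Let $\sigma_\lambda(t)\in\{0,1,2\}$ be the number of beads on them.
\end{definition}

As $t$ increases, a runner changes from bead to gap at the positions of its addable boxes, and from gap to bead at those of its removable boxes. So $\sigma_\lambda(t)$ is the number of addable boxes above $t$ minus the number of removable boxes above $t$. Adding one box at a time shows
\begin{equation}\label{eq:sigma}
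\sigma_\lambda(t)=\sigma_\emptyset(t)+D_\lambda(t-2a)-2D_\lambda(t)+D_\lambda(t+2a).
\end{equation}
The operation $\dagger$ negates positions and sites and interchanges beads and gaps. In particular $\sigma_{\lambda^\dagger}(t)=2-\sigma_\lambda(-t)$.

The $\ba$-invariants are known (see \cite[Chapter 22]{Lu03}). We derive them in the form that we need, by the argument which gives Kerov's transition measure \cite{Ke}.

\begin{lemma}\label{avalue}
If $\alpha$ is an addable box of $\rho$, then $2\ba_{\rho+\alpha}-2\ba_\rho=\int_{\theta(\alpha)}^\infty\sigma_\rho(t)\,dt$. Consequently
\[2\ba_\lambda=\sum_{\gamma}\sum_{c=1,2}(b_c-\theta(\gamma))_+ +\sum_{\{\gamma,\gamma'\}}\bigl(2a-|\theta(\gamma)-\theta(\gamma')|\bigr)_+,\]
where the sums run over the boxes and over the two-element sets of boxes of $\lambda$.
\end{lemma}
\begin{proof}
Let $P$ have shape $\rho$ and size $n-1$. Let $\alpha$ and $\beta$ run over the addable and the removable boxes of $\rho$, and put $p_\alpha:=s_\rho/s_{\rho+\alpha}$. We have $e_P=\sum_\alpha e_{P+\alpha}$. Applying $\tau$ gives $\sum p_\alpha=1$.

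The element $X_n$ is a standard basis element outside the Hecke algebra of $W_{n-1}$. Hence $\tau(e_PX_n)=0$, that is $\sum p_\alpha\xi(\alpha)=0$. Likewise $\tau(e_PT_{n-1})=0$ if $n\geq2$. Choose $P$ with the entry $n-1$ in $\beta$. The relation $T_{n-1}X_{n-1}=X_n(T_{n-1}-v^a+v^{-a})$ shows that the diagonal entry of $T_{n-1}$ at $f_{P+\alpha}$ is $(v^a-v^{-a})/(1-\xi(\beta)/\xi(\alpha))$.

Thus the rational function $\sum_\alpha p_\alpha/(1-u/\xi(\alpha))$ has the value $1$ at $u=0$, vanishes at every $\xi(\beta)$, and vanishes to second order at $\infty$. There are two more addable than removable boxes, so it equals $\prod_\beta(1-u/\xi(\beta))/\prod_\alpha(1-u/\xi(\alpha))$. Taking residues we find
\[\val p_\alpha=\sum_{\alpha'}(\theta(\alpha')-\theta(\alpha))_+-\sum_\beta(\theta(\beta)-\theta(\alpha))_+=\int_{\theta(\alpha)}^\infty\sigma_\rho(t)\,dt.\]
By \eqref{eq:sigma} the integral equals $\sum_c(b_c-\theta(\alpha))_++\sum_{\gamma\in\rho}(2a-|\theta(\gamma)-\theta(\alpha)|)_+$. The second formula follows by induction.
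\end{proof}

\subsection{Loadings}

The operators in this subsection, and the idea of sliding points along the line, are taken from Webster \cite{We}. We prove the few facts about them that are needed here.

For the moment regard the $X_i$ as indeterminates. Put $\cP:=\cA[X_1^{\pm1},\ldots,X_n^{\pm1}]$ and $\Delta:=\prod_{i<j}(X_j-X_i)$. Inside $\cP[\Delta^{-1}]\rtimes\mathfrak S_n$ the ring $\cP$ and the elements $\partial_i:=(X_{i+1}-X_i)^{-1}(1-s_i)$ generate the nil Hecke ring $\bigoplus_w\cP\partial_w$. The ring $\cP$ and the Demazure-Lusztig operators
\[T_i=v^a-v^{-a}(X_{i+1}-qX_i)\partial_i\qquad(1\leq i<n)\]
generate a copy of the affine Hecke algebra $H^{\mathrm{aff}}$ of $GL_n$ (see \cite{Lu89}). It maps onto $H$ by sending $T_i$ and $X_j$ to the elements of the same name.

\begin{definition}
A \emph{loading} is a real sequence $x=(x_1<\ldots<x_n)$ in which no difference equals $2a$. Put $F(x):=\{(i,j)\mid x_j-x_i>2a\}$. We write $\omega$ for any loading with $F(\omega)=\{(i,j)\mid i<j\}$.

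Let $\cD(y,x)$ be the set of all elements $\sum_w\phi_ww$ of the nil Hecke ring such that $\phi_w$ is divisible in $\cP[\Delta^{-1}]$ by $X_j-qX_i$ whenever $(i,j)\in F(y)\setminus wF(x)$.
\end{definition}

\begin{lemma}[cf.\ \cite{GKV}]\label{compose}
We have $\cD(z,y)\cD(y,x)\subseteq\cD(z,x)$ and $\cD(\omega,\omega)=H^{\mathrm{aff}}$.
\end{lemma}
\begin{proof}
A pair in $F(z)\setminus uwF(x)$ lies in $F(z)\setminus uF(y)$ or in $u(F(y)\setminus wF(x))$. This proves the first claim. The generators of $H^{\mathrm{aff}}$ lie in $\cD(\omega,\omega)$.

Conversely let $\sum g_w\partial_w\in\cD(\omega,\omega)$, and let $w$ have maximal length with $g_w\neq0$. Put $I:=F(\omega)\setminus wF(\omega)$. Then $\phi_w=\pm g_w/\prod_I(X_j-X_i)$. The $X_j-qX_i$ are pairwise non-associate primes of $\cP$ which do not divide $\Delta$. So $\prod_I(X_j-qX_i)$ divides $g_w$ in $\cP$. Up to a unit and shorter terms $T_w$ equals $\prod_I(X_j-qX_i)\partial_w$. We can therefore remove the term $g_w\partial_w$ by subtracting an element of $\cP T_w$, and conclude by induction.
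\end{proof}

\begin{lemmadef}\label{paths}
Move $n$ points on the line so that the following events happen one at a time, and attach an operator to each event.
\begin{enumerate}
\item The distance of $x_i<x_j$ passes through $2a$. The operator is $X_j-qX_i$ if the distance grows and $1$ if it shrinks.
\item The points $x_i$ and $x_{i+1}$ pass through each other. The operator of this \emph{collision} is $\partial_i$.
\end{enumerate}
The product $Z$ of the operators along a path from $x$ to $y$ lies in $\cD(y,x)$. Denote the product along the reversed path by $Z^\flat$. If $Z_1,Z_2$ belong to paths from $y$ to $\omega$ and $g\in\cP$, then $(Z_1gZ_2^\flat)^\flat=Z_2gZ_1^\flat$ holds in $H$.
\end{lemmadef}
\begin{proof}
At a collision $F(x)$ is $s_i$-stable and does not change. So each single operator lies in the required space, and Lemma \ref{compose} applies.

Let $*$ be the anti-involution which fixes rational functions and maps $s_i$ to $-s_i$. It fixes $\partial_i$. Put $G_x:=\prod_{F(x)}(X_j-qX_i)$. The rule $Z\mapsto G_xZ^*G_y^{-1}$ for $Z\in\cD(y,x)$ reverses products and fixes $\cP\subseteq\cD(x,x)$. It maps the operator of each event to that of the reversed event. On $H^{\mathrm{aff}}$ it fixes $T_i$, because $G_\omega/(X_{i+1}-qX_i)$ is $s_i$-invariant. Hence it induces $\flat$ on $H$.
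\end{proof}

For a bipartition $\mu$ put $V_\mu(x):=\cD(x,\omega)\otimes_{H^{\mathrm{aff}}}V_\mu$. Then $V_\mu(\omega)=V_\mu$, and $\cD(y,x)$ maps $V_\mu(x)$ to $V_\mu(y)$. Symmetric polynomials are central, so they act on $V_\mu(x)$ by the same scalars as on $V_\mu$. Thus $V_\mu(x)$ is the direct sum of generalised eigenspaces $V_\mu(x)_\zeta$ for $(X_1,\ldots,X_n)$, where $\zeta$ runs over the orderings of the labels of $\mu$.

We regard $\zeta_i$ as a label carried by the point $x_i$ and call $x_i-\val\zeta_i$ the \emph{height} of that point.

\begin{lemma}\label{slide}
Assume that the heights are distinct. If the labels, listed by increasing height, form the sequence $\xi_P$ of a standard tableau of shape $\mu$, then $V_\mu(x)_\zeta$ is a line. Otherwise it is zero.
\end{lemma}
\begin{proof}
The placements of the labelled points with a given order of the heights form an open convex set. It contains a loading $\omega$ in which the points are ordered by height. Move there along a generic path inside this set.

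At a collision $s_i=1-(X_{i+1}-X_i)\partial_i$ identifies the eigenspaces before and after the event. At the other events $x_j-x_i=2a$. There $\zeta_j\neq q\zeta_i$, because otherwise the two heights would be equal. The operators of the event and of its reverse compose to $X_j-qX_i$ in either order, so they are isomorphisms between the eigenspaces. This reduces the claim to $V_\mu(\omega)=V_\mu$.
\end{proof}

\subsection{A rational shadow for the Hecke algebra}

Fix a bipartition $\lambda$. Choose distinct numbers $\eta(\gamma)\in(0,1)$ for its boxes which increase along rows and down columns. Let $y$ be the loading with the points $\theta(\gamma)+\eta(\gamma)$, and let $X_\gamma$ be the variable which belongs to the point of $\gamma$. Labelling this point by $\xi(\gamma)$ gives a sequence $\xi$ with heights $\eta(\gamma)$. By Lemma \ref{slide} the space $V_\lambda(y)_\xi$ is a line. Define
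\[g:=\prod_\gamma(X_\gamma+\xi(\gamma))\prod_{\theta(\gamma)<b}(X_\gamma-v^b)\prod_{\theta(\gamma)<-b}(X_\gamma+v^{-b})\in\cP\]
and note that $g(\xi)\neq0$. We write $\mu\sqsubset\lambda$ if $\mu\sqsubseteq\lambda$ holds and $\lambda\sqsubseteq\mu$ does not.

\begin{lemma}\label{vanish}
If $g$ does not annihilate $V_\mu(y)_\zeta$, then either $\mu\sqsubset\lambda$, or $\mu=\lambda$ and $\zeta=\xi$.
\end{lemma}
\begin{proof}
The heights have the distinct non-zero fractional parts $\eta(\gamma)$. By Lemma \ref{slide} the eigenspace is a line, so $g(\zeta)\neq0$. By the same lemma the point of least height has the label $v^b$ or $-v^{-b}$. If its height were negative, a factor in the second or third product would vanish.

So all heights are positive. Since positions are integers, this means $\val\zeta_\gamma\leq\theta(\gamma)$ for all $\gamma$. Hence $\mu\sqsubset\lambda$ unless equality holds throughout. In that case $\zeta_\gamma=\pm\xi(\gamma)$, and the first product excludes the minus sign.
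\end{proof}

Let $P$ be a standard tableau of shape $\lambda$ with entries $P(\gamma)$. Move the points of $y$ along a straight line in $\IR^n$ to the places $\theta(\gamma)+NP(\gamma)$, where $N$ is large. Perturb the end point slightly so that the path is generic. Let $Z_P\in\cD(\omega,y)$ be its operator and $\ell(P)$ its number of collisions. Define
\[h_{PQ}:=Z_P\,g\,Z_Q^\flat\in H\qquad\text{and}\qquad E_{PQ}:=e_Ph_{PQ}e_Q.\]
Doing this for all $\lambda$, we order the set $\Pi$ of pairs of equal shape as follows. We put $(P',Q')<(P,Q)$ if the shapes satisfy $\lambda'\sqsubset\lambda$, or if they are equal and $\ell(P')+\ell(Q')<\ell(P)+\ell(Q)$. By Lemma \ref{form} the decomposition \eqref{eq:lines} is a $\Pi$-grading.

\begin{proposition}\label{shadow}
The $E_{PQ}$ are non-zero, and the spaces $N_{PQ}:=\IR\,v^{-\nu(E_{PQ})}h_{PQ}$ form a rational shadow.
\end{proposition}
\begin{proof}
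\emph{Step 1: Triangularity.} At both ends of the path of $P$, and hence everywhere on it, the heights increase along rows and down columns. Two boxes whose labels have the ratio $1$ or $q$ lie in the same component on equal or adjacent diagonals. One of them is then weakly north-west of the other, so their heights never agree. Therefore equal labels never collide, and $\zeta_j\neq q\zeta_i$ at every event of the first kind.

Each pair of points collides at most once. It follows that $\ell(P)$ is the least number of adjacent transpositions which turn $\xi$ into $\xi_P$. Now $\partial_i$ maps the $\zeta$-eigenspace into the sum of those for $\zeta$ and $s_i\zeta$, while the other operators preserve $\zeta$. Hence $Z_P$ maps $V_\lambda(y)_\xi$ into the span of $f_P$ and the $f_{P'}$ with $\ell(P')<\ell(P)$. Similarly the $\xi$-component of $Z_Q^\flat f_{Q'}$ vanishes unless $Q'=Q$ or $\ell(Q')<\ell(Q)$. Together with Lemma \ref{vanish} this proves condition a.

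\medbreak
\emph{Step 2: Leading terms.} Let $u$ span $V_\lambda(y)_\xi$. Write $e_PZ_Pu=c_Pf_P$, and let $c_P'u$ be the $\xi$-component of $Z_P^\flat f_P$. Put $\kappa_P:=g(\xi)c_Pc_P'$. Lemmas \ref{paths} and \ref{vanish} give
\begin{equation}\label{eq:EE}
E_{PQ}E_{PQ}^\flat=E_{PQ}E_{QP}=\kappa_P\kappa_Qe_P.
\end{equation}
By minimality of $\ell(P)$, only the terms which transpose the labels at every collision contribute to $c_P$ and $c_P'$. All the eigenspaces on the way are lines. So $c_Pc_P'$ is the product over all events of the scalars obtained by crossing and returning. This scalar is $\zeta_j-q\zeta_i$ for an event of the first kind and $-(\zeta_i-\zeta_{i+1})^{-2}$ for a collision. In particular $\kappa_P\neq0$, and so $E_{PQ}\neq0$.

Define the \emph{width} of $f\in K^\times$ by $\wid f:=-\val f-\val\overline f$. It is additive on products, and a non-zero element $\pm v^i\pm v^j$ has width $|i-j|$. Thus
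\[\wid g(\xi)=\sum_\gamma\sum_c(b_c-\theta(\gamma))_+.\]
Consider two boxes with $P(\gamma)<P(\gamma')$ and put $t:=\theta(\gamma')-\theta(\gamma)$. The difference of their points increases from a value in $(t-1,t+1)$ to a value above $2a$. It passes through $k\in\{-2a,0,2a\}$ if $k>t$, and does not if $k<t$. Such a passage contributes the width $|k-t|$ for $k=\pm2a$ and $-2|k-t|$ for $k=0$. In particular a passage with $k=t$ contributes nothing. The total for this pair of boxes is
\[(-2a-t)_+-2(-t)_++(2a-t)_+=(2a-|t|)_+.\]
Comparing with Lemma \ref{avalue} we obtain
\begin{equation}\label{eq:width}
\wid\kappa_P=2\ba_\lambda\quad\text{for every }P.
\end{equation}

\medbreak
\emph{Step 3: The two lattices.} We have $\tau(e_P)=s_\lambda^{-1}$. The involution $\iota$ commutes with $\flat$ and fixes $e_P$. So \eqref{eq:EE} and its image under $\iota$ yield
\[2\nu(E_{PQ})=\val(\kappa_P\kappa_Q)+2\ba_\lambda,\qquad 2\nu(\iota E_{PQ})=\val(\overline{\kappa_P\kappa_Q})+2\ba_\lambda.\]
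By \eqref{eq:width} these two numbers add up to zero. Hence $E:=v^{-\nu(E_{PQ})}E_{PQ}$ satisfies $\nu(E)=\nu(\iota E)=0$. This is condition b.
\end{proof}

\subsection{Ideals spanned by Kazhdan-Lusztig basis elements}

It remains to pass from real linear combinations of the $C_w$ to the $C_w$ themselves. The integrality argument for this is close to Rouquier's description of families as blocks \cite{Ro} and to Geck's leading matrix coefficients \cite{Ge02}.

\begin{theorem}\label{upper}
Let $\Lambda$ be an order ideal for $\sqsubseteq$, and let $e_\Lambda$ be the sum of the central idempotents of the $V_\lambda$ with $\lambda\in\Lambda$. Then $e_\Lambda KH$ is spanned by Kazhdan-Lusztig basis elements. In particular $\lambda\leLR\mu$ implies $\lambda\sqsubseteq\mu$.
\end{theorem}
\begin{proof}
The ideal $U:=e_\Lambda KH$ is canonical by Proposition \ref{shadow} and Theorem \ref{can}.

The element $X_i^2$ is diagonalisable with eigenvalues of the form $v^{2\theta}$, and the differences of distinct eigenvalues are units in $\IZ[[v]][v^{-1}]$. By Lagrange interpolation its spectral idempotents have coefficients in this ring. Membership in $\Lambda$ depends only on the multiset of positions, so $e_\Lambda$ is a sum of products of these idempotents.

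Multiplication by $e_\Lambda$ is an orthogonal projection and therefore preserves $\cL$. Its matrix in the standard basis is thus symmetric and idempotent, with entries in $\IZ[[v]]$. Its reduction $(p_{yw})$ modulo $v$ is an integer matrix with $p_{ww}=\sum_yp_{yw}^2$. So the reduction is the coordinate projection onto a subset $Y\subseteq W$, and $|Y|=\dim U$ by comparing traces.

Since $C_w\equiv T_w\bmod v\cL$, we get $U\cap M\subseteq\bigoplus_{w\in Y}\IR C_w$. Both sides have the same dimension because $U$ is canonical. Hence $U$ is spanned by the $C_w$ with $w\in Y$.

Consequently $Y$ is an order ideal for $\leLR$, and $\Lambda$ consists of the characters attached to the cells in $Y$. So $\Lambda$ is an order ideal for $\leLR$. Now take $\Lambda=\{\lambda\mid\lambda\sqsubseteq\mu\}$.
\end{proof}

\section{Induction and elementary moves}\label{sec:ind}

We now show that $\lambda\sqsubseteq\mu$ implies $\lambda\preceq_L\mu$. For $b\in a\IZ$ this amounts to the theorem of Guilhot and Jacon \cite{GJ}. The argument below treats all parameters together.

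\subsection{Truncated induction}

For $l\geq1$ let $J_l(\rho)$ denote any bipartition obtained from $\rho$ by raising its $l$ highest beads by one step. Ties may be broken in either way. The next lemma is a form of Lusztig's description of truncated induction in \cite[Chapter 22]{Lu03}.

\begin{lemma}\label{pieri}
Assume $\rho\preceq_L\rho'$. If $\lambda$ arises from $\rho$ by raising $l\geq1$ different beads by one step each, then $\lambda\preceq_LJ_l(\rho')$.
\end{lemma}
\begin{proof}
Consider the proper parabolic subgroup $W_{n-l}\times\mathfrak S_l$. By Pieri's rule (see \cite[Section 6.1]{GP}) the constituents of the character induced from $\rho\boxtimes\sgn$ arise by adding $l$ boxes in different rows. Hence $\rho\boxtimes\sgn\uparrow\lambda$ and $\rho'\boxtimes\sgn\uparrow J_l(\rho')$.

Raise the $l$ highest beads of $\rho'$ one at a time, starting at the top. When the $(j+1)$-th bead is about to move from $\theta-a$ to $\theta+a$, there are $j$ beads on sites $\geq\theta+a$ and all others are on sites $\leq\theta-a$. The integral in Lemma \ref{avalue} is then $2aj$. So the $\ba$-invariant grows by $a\binom l2$ in total, which is the $\ba$-invariant of the sign character of $\mathfrak S_l$. Thus $\rho'\boxtimes\sgn\rightsquigarrow J_l(\rho')$, and the claim follows with Remark \ref{product}.
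\end{proof}

\begin{remark}\label{lower}
Suppose that $\sigma_\mu(t)=0$ and that $\mu$ has $l$ beads above $t$. After lowering each of them by one step they still lie strictly above all other beads. Denote the resulting bipartition by $\mu^-$. Then $\mu=J_l(\mu^-)$ if $l\geq1$.
\end{remark}

\subsection{Two kinds of moves}

\begin{definition}
\leavevmode
\begin{enumerate}
\item A \emph{box move} leads from $\rho+\beta$ to $\rho+\alpha$, where $\alpha\neq\beta$ are addable boxes of $\rho$ with $\theta(\beta)\leq\theta(\alpha)$.
\item Let $t\in\IR\setminus\Theta$ and $t'=t+2aj$ with an integer $j\geq1$. Call one runner \emph{upper} and the other \emph{lower} according to the order of their sites at $t$. If $b\in a\IZ$, both choices are allowed. Suppose that $\sigma_\lambda(t)=\sigma_\lambda(t')=1$, with the bead at $t$ on the upper runner and the bead at $t'$ on the lower runner. An \emph{exchange} of length $j$ transfers each of these two beads to the other site at $t$ and at $t'$ respectively.
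\end{enumerate}
\end{definition}

If a move leads from $\lambda$ to $\mu$, then a move of the same kind and length leads from $\mu^\dagger$ to $\lambda^\dagger$.

\begin{example}
For $b<a$ the bipartition $((2),\emptyset)$ covers $(\emptyset,(2))$. They have no box in common and are related by an exchange of length $2$. So box moves alone do not generate $\sqsubseteq$.
\end{example}

\begin{proposition}\label{moves}
If a box move or an exchange leads from $\lambda$ to $\mu$, then $\lambda\preceq_L\mu$.
\end{proposition}
\begin{proof}
Let $\lambda=\rho+\beta$ and $\mu=\rho+\alpha$ with $\theta(\beta)<\theta(\alpha)$. Choose $t$ slightly below $\theta(\alpha)$. Then \eqref{eq:sigma} gives $\sigma_\lambda(t)>\sigma_\mu(t)$, so that $\sigma_\mu(t)=0$ or $\sigma_\lambda(t)=2$. After replacing $(\lambda,\mu)$ by $(\mu^\dagger,\lambda^\dagger)$ if necessary, we have $\sigma_\mu(t)=0$ for some $t$ between the two positions. Write $\mu=J_l(\mu^-)$ as in Remark \ref{lower}. The bead of $\alpha$ is among the $l$ lowered beads and the bead of $\beta$ is not. Therefore $\lambda$ arises from $\mu^-$ by raising the other $l-1$ lowered beads and the bead of $\beta$. Now apply Lemma \ref{pieri}.

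If $\theta(\beta)=\theta(\alpha)=\theta$, then $\rho$ has two beads at $\theta-a$ and $\sigma_\rho(\theta+a)=0$. Lower the $l\geq0$ beads above $\theta+a$ to obtain $\rho^-$. Then $\lambda$ and $\mu$ are the two choices for $J_{l+1}(\rho^-)$, and Lemma \ref{pieri} applies again.

For exchanges we use induction on the length $j$, for all $n$ at once. An exchange of length $1$ is a box move, where $\rho$ has both beads at $t$. For $j>1$ put $t'':=t+2a$. The bipartitions $\lambda$ and $\mu$ agree at $t''$.

If they have one bead there, the exchange is a composition of two shorter ones. We exchange at $(t'',t')$ first if this bead is on the upper runner, and at $(t,t'')$ first otherwise. If they have no bead there, then $\lambda=J_l(\lambda^-)$ and $\mu=J_l(\mu^-)$ with the same $l\geq1$. An exchange of length $j-1$ leads from $\lambda^-$ to $\mu^-$, so the induction hypothesis and Lemma \ref{pieri} give the claim. The case of two beads reduces to this one by $\dagger$.
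\end{proof}

\begin{lemma}\label{generate}
If $\lambda\sqsubseteq\mu$, then a sequence of box moves and exchanges leads from $\lambda$ to $\mu$.
\end{lemma}

This statement involves only the abacus. It is proved in the appendix.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{generate} and Proposition \ref{moves}, $\lambda\sqsubseteq\mu$ implies $\lambda\preceq_L\mu$. This implies $\lambda\leLR\mu$ by Theorem \ref{geck}.a, which in turn implies $\lambda\sqsubseteq\mu$ by Theorem \ref{upper}.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Geck's conjecture}

\begin{corollary}
The preorders $\leLR$ and $\preceq_L$ coincide for every finite Coxeter group and every positive weight function.
\end{corollary}
\begin{proof}
On a direct product $\leLR$ is the product preorder. By Remark \ref{product} and Theorem \ref{geck}.a we may therefore assume that $W$ is irreducible. Unequal parameters then occur only in types $I_2(m)$, $F_4$ and $B_n$. Theorems \ref{geck}.b and \ref{main} cover all cases.
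\end{proof}

\subsection{Comparison with the dominance order}

Let $ra<b<(r+1)a$ with an integer $r\geq0$. The order $\sqsubseteq$ depends only on $r$, so we compute it with $a=1$ and $b=r+\frac12$. The beads of $\lambda$ are then the numbers $\pi_i-i+\frac12$ of a partition $\pi=\pi_r(\lambda)$. This is the usual bijection onto the partitions with $2$-core $(r,r-1,\ldots,1)$ and $2$-weight $n$. A box of position $\theta$ corresponds to a domino whose squares have the contents $\theta\pm\frac12$.

With cells labelled by their characters, statement (c$^+$) of \cite[Remark 1.2]{BGIL} says that $\lambda\leLR\mu$ is equivalent to the dominance relation $\pi_r(\lambda)\trianglelefteq\pi_r(\mu)$.

\begin{theorem}
Let $ra<b<(r+1)a$.
\begin{enumerate}
\item $\lambda\leLR\mu$ holds if and only if some bijection from the squares of $\pi_r(\lambda)$ to those of $\pi_r(\mu)$ raises every content by a non-negative even integer.
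\item $\lambda\leLR\mu$ implies $\pi_r(\lambda)\trianglelefteq\pi_r(\mu)$.
\item The converse of b.\ holds for all bipartitions of $n$ if and only if $n\leq2r+4$.
\end{enumerate}
\end{theorem}
\begin{proof}
a. Each domino has one square of even and one of odd content. For $k\in\IZ$ the number of squares outside the core with content in $\{k,k+2,\ldots\}$ is therefore $D_\lambda(k-1)$. Now apply Theorem \ref{main}.

b. Up to a summand independent of $\pi$, the number of squares of content $\geq k$ is $\sum_i(\pi_i-i-k+1)_+$. By the Hardy-Littlewood-P\'olya criterion for majorisation, dominance is equivalent to the comparison of these numbers for all $k$. With $d:=D_\mu-D_\lambda$ this says
\[\pi_r(\lambda)\trianglelefteq\pi_r(\mu)\iff d(k-1)+d(k)\geq0\text{ for all }k\in\IZ.\]

c. Suppose that dominance holds and $d(k)<0$. Then $d(k\pm1)\geq1$. So $\lambda$ has at least two boxes of position $k+\frac12$, and $\mu$ has at least two of position $k-\frac12$. These positions belong to different components.

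A partition with two boxes of content $c$ has at least $1-2c$ boxes of larger content and at least $1+2c$ boxes of smaller content. Thus two boxes of position $\theta$ force at least $1+b-\theta$ higher boxes if they lie in the first component, and at least $1+b+\theta$ lower boxes if they lie in the second.

If $k+\frac12$ belongs to the first component, then $D_\mu(k+1)\geq D_\lambda(k+1)+1\geq b-k+\frac32$, and $\mu$ has at least $b+k+\frac52$ boxes below $k$. Otherwise $D_\lambda(k)\geq D_\mu(k)+1\geq b-k+\frac52$, and $\lambda$ has at least $b+k+\frac32$ boxes below $k$. In both cases $n\geq2b+4=2r+5$.

Conversely let $n\geq2r+5$ and consider
\[\lambda:=((2,2,1^{n-4}),\emptyset),\qquad\mu:=(\emptyset,(r+3,r+2,1^{n-2r-5})).\]
After subtracting $r$, the four highest positions are $\frac52,\frac12,\frac12,-\frac32$ for $\lambda$ and $\frac72,\frac32,-\frac12,-\frac12$ for $\mu$. The third entries show $\lambda\not\sqsubseteq\mu$. The shifted contents of these dominoes are
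\[3,2,1,1,0,0,-1,-2\qquad\text{and}\qquad4,3,2,1,0,0,-1,-1,\]
and they do compare termwise. From there on the positions of $\lambda$ drop by exactly $2$ at each step and those of $\mu$ by at most $2$. Hence $\pi_r(\lambda)\trianglelefteq\pi_r(\mu)$.
\end{proof}

\begin{remark}
Statement (c$^+$) was checked by computer for $n\leq4$ in \cite{BGIL}. By part c.\ these are exactly the ranks in which it holds for every $r$.
\end{remark}

\subsection{Varying the parameters}

\begin{corollary}
Let $r\geq1$ be an integer. The preorder $\leLR$ on $\Irr(W_n)$ for $b=ra$ is generated by the two orders for $(r-1)a<b<ra$ and $ra<b<(r+1)a$.
\end{corollary}
\begin{proof}
By Theorem \ref{main} this is a statement about $\sqsubseteq$. The inequalities which define $\sqsubseteq$ persist when $b/a$ tends to $r$. Conversely every move for $b=ra$ remains a move when $b$ is slightly increased or when $b$ is slightly decreased, and moves go upwards for $\sqsubseteq$. Now use Lemma \ref{generate}.
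\end{proof}

\appendix
\section{Proof of Lemma \ref{generate}}

Number the components of $\IR\setminus\Theta$ in increasing order by the integers and call them \emph{slots}. Translation by $2a$ shifts the slots by $m$, where $m=1$ if $b\in a\IZ$ and $m=2$ otherwise. The functions $d:=D_\mu-D_\lambda\geq0$ and $\delta:=\sigma_\mu-\sigma_\lambda$ are constant on slots, and \eqref{eq:sigma} becomes
\begin{equation}\label{eq:delta}
\delta(t)=d(t-m)-2d(t)+d(t+m).
\end{equation}
If $m=2$, the slots $p$ and $p+1$ share exactly one site. Let $f(p)\in\{0,\pm1\}$ be the number of beads of $\mu$ on it minus that of $\lambda$. Each box between the slots $p-1$ and $p$ brings a bead to this site, and each box between $p+1$ and $p+2$ takes one away. Therefore
\begin{equation}\label{eq:f}
f(p)=d(p-1)-d(p)-d(p+1)+d(p+2),\qquad\delta(t)=f(t-1)+f(t).
\end{equation}
We use induction on $\sum_td(t)$. If $d\neq0$, it suffices to find a move starting at $\lambda$ or ending at $\mu$ which decreases $d$ and keeps it non-negative.

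\medbreak
\emph{Case 1: $d=0$.}

For $m=2$ the position of a box determines its component, so $\lambda=\mu$. For $m=1$ we have $\sigma_\lambda=\sigma_\mu$, so the two bipartitions differ only at slots with a single bead. Each runner carries equally many of these beads in $\lambda$ and in $\mu$. Since either runner may be called upper, exchanges transform $\lambda$ into $\mu$.

\medbreak
\emph{Case 2: $d\neq0$, $m=2$, and no two consecutive values of $d$ are positive.}

Choose a maximal progression $t_1,t_1+2,\ldots,t_2$ on which $d$ is positive. Then $d$ vanishes at $t_1-2$, $t_1\pm1$, $t_2\pm1$ and $t_2+2$. By \eqref{eq:f} we have
\[f(t_1-2)=1,\quad f(t_1-1)=-1,\quad f(t_2)=-1,\quad f(t_2+1)=1.\]
So $\lambda$ has a single bead at the slot $t_1-1$, on the upper runner, and a single bead at $t_2+1$, on the lower runner. Perform this exchange. For each slot $t$ of the progression it removes one box at the lower end of $t$ and adds one at the upper end. Thus $d$ decreases by $1$ on the progression and is unchanged elsewhere.

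\medbreak
\emph{Case 3: There are slots $l$ and $u>l+m$ with $d(l)=d(u)=0$ and $d>0$ between them.}

This covers all remaining situations. We consider only boxes whose positions lie between the slots $l$ and $u$. A box move between two such boxes with $\theta(\beta)<\theta(\alpha)$ decreases $d$ and keeps it non-negative, so it is enough to find one. We claim:
\begin{enumerate}
\item $\delta(l)>0$ and $\delta(u)>0$.
\item At least two of the sites at the slots $l+1,\ldots,u-1$ carry a bead in $\lambda$ and a gap in $\mu$.
\item $\delta(t)<0$ for some $l<t<u$.
\end{enumerate}
Part a.\ follows from \eqref{eq:delta}. For $m=1$ the other two parts follow from
\[\sum_{l<t<u}\delta(t)=-d(l+1)-d(u-1)\leq-2.\]
For $m=2$ they follow from \eqref{eq:f}, which gives
\[\sum_{p=l+1}^{u-2}f(p)=-d(l+2)-d(u-2)\leq-2,\]
\[\sum_{l<t<u}\delta(t)=f(l)+f(u-1)+2\sum_{p=l+1}^{u-2}f(p)\leq-2.\]

For $t$ as in c.\ we have $\sigma_\lambda(t)=2$ or $\sigma_\mu(t)=0$. Replacing $(\lambda,\mu)$ by $(\mu^\dagger,\lambda^\dagger)$ reflects $d$, so we may assume $\sigma_\lambda(t)=2$. By a.\ we have $\sigma_\lambda(l),\sigma_\lambda(u)\leq1$. Hence $\lambda$ has a removable box $\beta$ between $l$ and $t$, and an addable box $\alpha$ between $t$ and $u$. If they can be chosen in different components, the box move from $\lambda$ to $\lambda-\beta+\alpha$ finishes the proof.

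Otherwise all such boxes lie in one component. The other runner has a bead at $t$, no removable box between $l$ and $t$, and no addable box between $t$ and $u$. So it has beads at $l$ and at $u$. Now a.\ forces $\sigma_\mu(l)=\sigma_\mu(u)=2$.

By b.\ the bipartition $\mu$ has gaps on two different sites $x\leq x'$ in this range. Going down from $x$ on its runner, we meet an addable box $\beta$ of $\mu$ with $\theta(\beta)\leq x-a$ before we reach the slot $l$. Going up from $x'$, we meet a removable box $\alpha$ with $\theta(\alpha)\geq x'+a$ before we reach $u$. If the two boxes lie in the same component, then $x'-x\geq2a$ and so $\theta(\alpha)-\theta(\beta)\geq4a$. In any case they are not adjacent. Therefore $\mu-\alpha+\beta$ is a bipartition, and a box move leads from it to $\mu$. \qed

\end{document}
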